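\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title{On polyhedral parameterizations of Teichm\"uller spaces of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Teichm\"uller space of a surface with boundary is a union of convex cells indexed by arc systems. We construct such a decomposition for a closed surface bounding a handlebody. Every complex structure on the surface carries a unique Jenkins--Strebel differential whose cylinders are meridians of length $1$ and for which no meridian has horizontal length less than $1$. This decomposes the Teichm\"uller space into convex polyhedra, invariantly under the handlebody group, and gives every Schottky group a canonical metric tree. The area of the differential is, up to sign, a pluricomplex Green function. We also show that no construction which continuously selects disjoint curves can be invariant under the whole mapping class group.
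\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$. The isotopy classes of complex structures on $S$, or equivalently of hyperbolic metrics, form the Teichm\"uller space $T(S)$, a complex manifold of dimension $3g-3$.

When a surface has punctures or boundary, its Teichm\"uller space has natural descriptions by convex polytopes. Strebel differentials \cite{st,ha} and the hyperbolic constructions of Penner \cite{pe}, Bowditch--Epstein \cite{be} and Ushijima \cite{us} give cell decompositions indexed by arc systems. For a surface with geodesic boundary, Luo \cite{l1,l2} attached coordinates $\psi_\lambda$ to an ideal triangulation. He showed for $\lambda\geq0$, and Guo \cite{guo} showed for $\lambda<0$, that their image is a convex polytope cut out by inequalities on paths and cycles of edges. These coordinates also lead to the decomposition by arc systems \cite{mo,gl}. All of these constructions start from the punctures or the boundary. On a closed surface of genus $2$ the Weierstrass points can be used instead, but this does not carry over to higher genus, see \cite{acis}. In this paper we show that a handlebody bounded by $S$ can take the place of the boundary, in every genus. The decomposition by arc systems turns out to be the real locus of the resulting structure.

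We first recall some terminology. A \emph{curve} is an isotopy class of essential simple closed curves, and a \emph{multicurve} is a non-empty set of distinct disjoint curves. The length of a curve in a metric is the infimum over its representatives. Let $MF$ be the space of measured foliations on $S$ and $i(\cdot,\cdot)$ the intersection number. A pair $(h,v)$ \emph{fills} if $i(h,\mu)+i(v,\mu)>0$ for all non-zero $\mu\in MF$.

A non-zero holomorphic quadratic differential $q=(dx+i\,dy)^2$ has a flat metric $|q|^{1/2}$, a horizontal foliation $h(q)$ with measure $|dy|$, and a vertical foliation $v(q)$ with measure $|dx|$. It is \emph{Jenkins--Strebel} if $h(q)=\sum_{\gamma\in\Gamma}h_\gamma\gamma$ for a multicurve $\Gamma$ and weights $h_\gamma>0$. The surface is then a union of flat cylinders $C_\gamma$ of height $h_\gamma$ and circumference $i(v(q),\gamma)$, glued along the \emph{critical graph}. We call the curves of $\Gamma$ the \emph{cores} of $q$.

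We will use two classical theorems. The first is from \cite{hm,gm}. The second is from \cite{je}, see also \cite[\S21]{st}.

\begin{theorem}[Hubbard--Masur, Gardiner--Masur]\label{gm}
The map $q\mapsto(h(q),v(q))$ is a homeomorphism from the bundle of non-zero holomorphic quadratic differentials over $T(S)$ onto the set of filling pairs in $MF\times MF$.
\end{theorem}

\begin{theorem}[Jenkins]\label{jenkins}
For each $X\in T(S)$ and each multicurve $\Gamma$ there is a Jenkins--Strebel differential on $X$ whose cores belong to $\Gamma$, whose cylinders have circumference $1$, and in whose flat metric every curve of $\Gamma$ has length at least $1$.
\end{theorem}

Now suppose $S$ is a boundary component of a compact orientable $3$-manifold $V$. A \emph{meridian} is a curve on $S$ which is null-homotopic in $V$. We assume that there is at least one meridian. The main example is a handlebody. A \emph{disc system} is a multicurve consisting of meridians. Let $\Mod(V)$ be the group of mapping classes of $S$ which preserve the set of meridians. For a handlebody this is the handlebody group.

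Let $\J$ be the set of Jenkins--Strebel differentials whose cores are meridians and whose cylinders all have circumference $1$. We call $q\in\J$ \emph{taut} if $i(v(q),m)\geq1$ for every meridian $m$. The main results are the following two theorems.

\begin{theorem}\label{main}
Every $X\in T(S)$ carries exactly one taut differential $q_X$. The map $X\mapsto q_X$ is a $\Mod(V)$-equivariant homeomorphism from $T(S)$ onto the set of taut differentials.

Up to a set of measure zero, $|q_X|^{1/2}$ is the unique conformal metric of least area in which every meridian has length at least $1$. Its area $M(X)$ is the largest total modulus of a family of disjoint annuli in $X$ whose cores are meridians.
\end{theorem}

Taut differentials can be listed combinatorially. Let $\Gamma$ be a disc system and $S_\Gamma$ the compact surface obtained by cutting $S$ along $\Gamma$. An \emph{arc system} $A$ in $S_\Gamma$ is a set of disjoint, pairwise non-isotopic essential arcs. It \emph{fills} if it cuts $S_\Gamma$ into discs. Thus the maximal arc systems are the ideal triangulations by hexagons. For $z\in\R^A$ and a curve $c$ in $S_\Gamma$, possibly parallel to the boundary, put
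$$z(c)=\sum_{e\in A}i(c,e)\,z(e).$$

Suppose $A$ fills, $z>0$, and $z(c)=1$ for each boundary circle $c$. Give the edge dual to $e$ in the dual ribbon graph the length $z(e)$. For each $\gamma\in\Gamma$ attach to this graph a cylinder of circumference $1$, height $h_\gamma$ and twist $t_\gamma$. The result is a point of $T(S)$. We regard $t_\gamma+ih_\gamma$ as a point of the upper half plane $\HH$.

\begin{theorem}\label{cells}
For a disc system $\Gamma$ and a filling arc system $A$ in $S_\Gamma$, let $P(\Gamma,A)$ be the set of $z\in\R^A$ satisfying

1. $z(e)>0$ for each $e\in A$;

2. $z(c)=1$ for each boundary circle $c$ of $S_\Gamma$;

3. $z(m)\geq1$ for each meridian $m$ in $S_\Gamma$.

Then $P(\Gamma,A)$ is a bounded convex polytope, possibly empty and with some faces removed. Gluing defines a bijection
$$\bigsqcup_{(\Gamma,A)}P(\Gamma,A)\times\HH^\Gamma\longrightarrow T(S)$$
which is a homeomorphism of each piece onto its image. The images of the products of the open faces of $P(\Gamma,A)$ with $\HH^\Gamma$ form a locally finite, $\Mod(V)$-invariant decomposition of $T(S)$ into cells. The closure of each cell is a union of cells.
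\end{theorem}

For example, a pants decomposition by meridians contributes one cell $\HH^{3g-3}$. A four-holed sphere in $S_\Gamma$ with tetrahedral dual graph contributes the factor $\{a+b+c=1,\ 0<a,b,c\leq\frac12\}$, where $a,b,c$ are the common lengths of opposite edges.

Let $V$ be a handlebody, so that $\pi_1(V)$ is the free group $F_g$. The quotient of $T(S)$ by the kernel of the surjection $\Mod(V)\to\Out(F_g)$ is the space $\mathcal S_g$ of marked Schottky groups \cite{he}. Let $\mathcal T_X$ be the $F_g$-tree dual to the discs bounded by the cores of $q_X$, with edge lengths $h_\gamma$. A \emph{free splitting} is a minimal non-trivial action of $F_g$ on a metric simplicial tree with trivial edge stabilizers. Free splittings form the cone over the simplicial completion of Outer space.

\begin{corollary}\label{schottky}
Let $V$ be a handlebody.

(1) The map $X\mapsto\mathcal T_X$ induces a continuous $\Out(F_g)$-equivariant surjection from $\mathcal S_g$ onto the space of free splittings.

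(2) The translation length in hyperbolic $3$-space of an element of the Schottky group is at least $2\pi$ times its translation length in $\mathcal T_X$.

(3) Let $V=F\times[0,1]$ for a compact oriented surface $F$ with boundary, and embed $T(F)$ in $T(S)$ by doubling. For $X\in T(F)$ we have $v(q_X)=\frac12\partial F$, and $X\mapsto h(q_X)$ is the double of the classical parameterization of $T(F)$ by weighted filling arc systems.
\end{corollary}

The function $M$ can also be characterized by complex analysis. Put $\sigma(X)=\sum\pi/\ell_X(m)$, the sum being over the meridians of hyperbolic length $\ell_X(m)<1$. The next theorem says that $-M$ is the pluricomplex Green function with poles at the surfaces pinched along meridians.

\begin{theorem}\label{green}
The Teichm\"uller discs determined by the differentials $q_X$ partition $T(S)$, and $M$ is harmonic on each of them. The function $M$ is locally $C^{1,1}$, and $-M$ is plurisubharmonic. It is the largest plurisubharmonic function $u\leq0$ on $T(S)$ for which $u+\sigma$ is bounded above.
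\end{theorem}

Our decomposition is not invariant under the whole mapping class group. This cannot be avoided by any method which selects a weighted multicurve continuously.

\begin{theorem}\label{nogo}
If $G$ has finite index in the mapping class group of $S$, there is no continuous $G$-equivariant map from $T(S)$ to the curve complex of $S$.
\end{theorem}

The closest earlier work is in string theory. The least area problem, and polytopes of ribbon graphs with a lower bound on the lengths of cycles, are due to Saadi and Zwiebach \cite{sz,z1}. Zwiebach solved the problem by quadratic differentials for punctured spheres \cite{z1} and for arcs on bordered surfaces \cite{z2}. For the family of all curves in positive genus, shortest curves may cross and the extremal metric is not expected to be flat \cite{hz}. What prevents crossing here is the classical surgery of meridians along waves, compare Maskit \cite{mk} and Masur \cite{ms}.

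Hainaut--Petersen \cite{hp} and Petersen--Wade \cite{pw} model the handlebody group on the part of $T(S)$ where meridians are very short. Ramadas, Silversmith, Vogtmann and Winarski \cite{rsvw} relate Outer space to the boundary of $\mathcal S_g$. Non-archimedean Schottky groups have a canonical skeleton in Outer space \cite{ul,pt}, and Corollary \ref{schottky} provides a counterpart for all complex Schottky groups. When there is only one meridian, $M$ is the reciprocal of its extremal length, and the plurisubharmonicity of $-M$ is due to Miyachi \cite{mi}.

Section 2 contains the lemmas on meridians in flat surfaces. Theorems \ref{main} and \ref{cells} are proved in section 3, and the remaining statements in sections 4, 5 and 6.

\section{Meridians in a Jenkins--Strebel surface}

We use the following standard form of the Dehn--Thurston coordinates, see \cite{ph,hm,cf}. For a multicurve $\Gamma$, let $MF(\Gamma)$ be the open set of foliations which fill together with $\Gamma$. Straighten $v\in MF(\Gamma)$ to a geodesic lamination and cut it along $\Gamma$. This gives a weighted filling arc system $z=\cut_\Gamma(v)$ in $S_\Gamma$, with the following properties.

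\smallskip
(a) We have $z(c)=i(v,c)$ for every curve $c$ in $S_\Gamma$.

(b) The map $\cut_\Gamma$ is a principal $\R^\Gamma$-bundle, the action being by twisting. Its base is the space of weighted filling arc systems which have equal total weight on the two sides of each $\gamma\in\Gamma$. This space is a locally finite union of convex cones.

(c) If all $h_\gamma>0$, the differential with foliations $(\sum h_\gamma\gamma,v)$ is obtained by gluing cylinders of heights $h_\gamma$ to the metric ribbon graph dual to $z$. For a fixed arc system, the edge lengths, heights and twists are real linear functions of the period coordinates of a stratum.

(d) If $\Gamma\subset\Gamma'$, the support of $\cut_{\Gamma'}(v)$ is determined by the support of $\cut_\Gamma(v)$. It is obtained by putting the arcs in minimal position with $\Gamma'\setminus\Gamma$ and cutting them.

\begin{lemma}\label{area}
Let $q\in\J$. Let $\rho$ be a Borel conformal metric on the same Riemann surface in which each core of $q$ has length at least $1$. Then $\Area(\rho)\geq\Area(q)$, with equality only if $\rho=|q|^{1/2}$ almost everywhere.
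\end{lemma}

\begin{proof}
Write $\rho=r|q|^{1/2}$. Integrating first over the closed horizontal leaves gives $\int r\,|q|\geq\sum h_\gamma=\Area(q)$. Hence
$$0\leq\int(r-1)^2|q|\leq\Area(\rho)-\Area(q).\qedhere$$
\end{proof}

\begin{lemma}\label{limit}
Suppose $q_n\in\J$ converge to a non-zero differential $q$. Then along a subsequence all $q_n$ have the same set of cores $\Gamma'$. Moreover $q\in\J$, and the cores of $q$ belong to $\Gamma'$.
\end{lemma}

\begin{proof}
The function $i(h(p),\mu)+i(v(p),\mu)$ is continuous in $(p,\mu)$, homogeneous in $\mu$, and positive for $\mu\neq0$. For $p$ in the compact set $\{q_n\}\cup\{q\}$ it is therefore at least $\varepsilon\ell(\mu)$, where $\varepsilon>0$ and $\ell$ is the length in a fixed hyperbolic metric. The function equals $1$ when $p=q_n$ and $\mu$ is a core of $q_n$. So only finitely many cores occur, and we may assume that the set of cores is a fixed $\Gamma'$.

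The foliations supported on $\Gamma'$ form a closed cone, which contains $h(q)$. By continuity $i(v(q),\gamma)=1$ for all $\gamma\in\Gamma'$. Thus $q\in\J$.
\end{proof}

The next lemma is the only place in sections 2 and 3 where the $3$-manifold is used.

\begin{lemma}\label{wave}
Let $q\in\J$ have set of cores $\Gamma$. If $i(v(q),m)\geq1$ for every meridian $m$ disjoint from $\Gamma$, then $q$ is taut.
\end{lemma}

\begin{proof}
Let $m$ be a meridian which crosses $\Gamma$, and let $\varepsilon>0$. Represent $\Gamma$ by the central leaves of the cylinders. Choose a simple representative $c$ of $m$, transverse to $\Gamma$, with
$$\int_c|dx|<i(v(q),m)+\varepsilon.$$
A horizontal segment minimizes $\int|dx|$ among the arcs homotopic to it with fixed endpoints. So an innermost bigon between $c$ and $\Gamma$ can be removed while keeping this inequality. We may therefore assume that there is no bigon.

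Let $\widehat S$ be a component of the preimage of $S$ in the universal cover of $V$. Every meridian lifts homeomorphically to $\widehat S$. Two transverse closed curves in the boundary of a simply connected $3$-manifold meet an even number of times. Hence each simple closed curve in $\widehat S$ separates, and the graph dual to the lifts of $\Gamma$ is a tree.

A lift of $c$ traces a non-constant closed path in this tree. The image of the path is a finite subtree with at least two leaves. At a leaf the path arrives and departs along the same edge. We obtain two subarcs $b_1,b_2$ of $c$ with disjoint interiors. Each of them has interior disjoint from $\Gamma$, and has a lift which leaves a lift of some $\gamma\in\Gamma$ and returns to that same lift from the same side.

Let $b$ be one of these arcs. Its endpoints divide $\gamma$ into horizontal segments $a',a''$ whose lengths satisfy $|a'|+|a''|=1$. The closed curves $b\cup a'$ and $b\cup a''$ are simple and can be pushed off $\Gamma$. They are essential because there is no bigon. They lift to closed curves in $\widehat S$, so they are meridians. By the hypothesis,
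$$\int_b|dx|+|a'|\geq1,\qquad\int_b|dx|+|a''|\geq1.$$
Adding these gives $\int_b|dx|\geq\frac12$. Since this holds for both $b_1$ and $b_2$, we have $\int_c|dx|\geq1$. Now let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{finite}
Let $A$ be a filling arc system in $S_\Gamma$.

(1) If $z\in\R^A_{>0}$ and $R>0$, only finitely many curves $c$ in $S_\Gamma$ satisfy $z(c)\leq R$.

(2) There is a finite set $\mathcal M$ of meridians in $S_\Gamma$ with the following property. For every other meridian $m$ in $S_\Gamma$ there is $m_0\in\mathcal M$ such that $z(m)>z(m_0)$ for all $z\in\R^A_{>0}$.
\end{lemma}

\begin{proof}
Since $A$ fills, only finitely many curves have a given vector $(i(c,e))_{e\in A}$. This proves (1). By Dickson's lemma, a set of non-negative integer vectors has finitely many minimal elements in the coordinatewise order. For (2), take the meridians whose vectors are minimal among the vectors of meridians.
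\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cells}}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $X\in T(S)$. We first prove existence. By Theorem \ref{jenkins}, the set $\J_X$ of elements of $\J$ on $X$ is non-empty. Apply Lemma \ref{area} to the hyperbolic metric divided by its systole $s(X)$. This gives
\begin{equation}\label{bound}
\Area(q)\leq4\pi(g-1)/s(X)^2\qquad\text{for all }q\in\J_X.
\end{equation}
So a sequence in $\J_X$ along which the area tends to its supremum has a subsequence with a non-zero limit $q$. By Lemma \ref{limit}, $q\in\J_X$. Thus $q$ has the largest area in $\J_X$. Let $\Gamma$ be its set of cores and $z=\cut_\Gamma(v(q))$.

Let $m$ be a meridian disjoint from $\Gamma$. Apply Theorem \ref{jenkins} to $\Gamma\cup\{m\}$ to get $q'\in\J_X$. Each core of $q$ has length at least $1$ in $|q'|^{1/2}$, while $\Area(q')\leq\Area(q)$. By Lemma \ref{area}, $|q'|=|q|$. Therefore $m$ has length at least $1$ in $|q|^{1/2}$. But $m$ is homotopic to a closed path of length $z(m)$ in the critical graph of $q$. Hence $i(v(q),m)=z(m)\geq1$, and $q$ is taut by Lemma \ref{wave}.

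Next let $q$ be any taut differential on $X$. The flat length of a curve $m$ is at least $i(v(q),m)$, so every meridian has length at least $1$ in $|q|^{1/2}$. By Lemma \ref{area}, this is the unique metric of least area with that property.

If $q'$ is also taut, it follows that $|q'|=|q|$, so $q'=e^{2i\theta}q$ for a constant $\theta$. A closed horizontal leaf of $q'$ is a meridian on which the measure $|dx|$ of $q$ has total mass $|\cos\theta|$. Since $q$ is taut, $|\cos\theta|\geq1$, and $q'=q$. This proves uniqueness, and hence equivariance.

An annulus whose core is a meridian has $|q_X|$-area at least its modulus, by the length--area inequality. So disjoint annuli of this kind have total modulus at most $M(X)$. Equality holds for the cylinders $C_\gamma$, whose moduli are $h_\gamma$.

Finally let $X_n\to X$. The areas $M(X_n)$ are bounded above by \eqref{bound}. They are bounded away from $0$, since they are at least the moduli of a fixed annulus about a meridian. So every subsequence of $q_{X_n}$ has a further subsequence with a non-zero limit $q$ on $X$. By Lemma \ref{limit} and the continuity of intersection numbers, $q$ is taut. Thus $q=q_X$, and $X\mapsto q_X$ is continuous. Its inverse is the bundle projection.
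\end{proof}

\begin{proof}[Proof of Theorem \ref{cells}]
Conditions 1 and 2 imply $0<z(e)\leq1$. By Lemma \ref{finite}(2), finitely many inequalities in condition 3 imply the others, and make the others strict. So $P(\Gamma,A)$ is a bounded convex polytope from which the faces $z(e)=0$ are removed. It has finitely many open faces. These are the sets on which
$$E(z)=\{m \mid m\text{ is a meridian disjoint from }\Gamma,\ z(m)=1\}$$
is constant.

By (a), (c) and Lemma \ref{wave}, the set $P(\Gamma,A)\times\HH^\Gamma$ parameterizes homeomorphically the taut differentials with cores $\Gamma$ and arc system $A$. Theorem \ref{main} now gives the bijection. The cells are labelled by the triples $(\Gamma,A,E)$, and $\Mod(V)$ permutes them. From now on we identify a point $X$ with the pair $(h(q_X),v(q_X))$. By Theorems \ref{gm} and \ref{main}, this preserves the topology.

We prove local finiteness. Suppose points $(h_n,v_n)$ of pairwise distinct cells converge to $(h,v)$. By Lemma \ref{limit} we may assume that all $h_n$ have the same support $\Gamma'$, which contains the support of $h$. Then $v\in MF(\Gamma')$ and $\cut_{\Gamma'}(v_n)\to\cut_{\Gamma'}(v)$. By (b), only finitely many arc systems occur among the $\cut_{\Gamma'}(v_n)$. Each of them accounts for finitely many cells, which is a contradiction.

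It remains to study closures. Let $D,D'$ be the cells with labels $(\Gamma,A,E)$ and $(\Gamma',A',E')$. Suppose some $(h,v)\in D$ lies in the closure of $D'$. We must show that every $(k,w)\in D$ does too.

By Lemma \ref{limit}, $\Gamma\subset\Gamma'$. Choose $(h',v')\in D'$ close to $(h,v)$, and put
$$z=\cut_\Gamma(v),\qquad z'=\cut_\Gamma(v'),\qquad u=\cut_\Gamma(w).$$
Then $z'$ is close to $z$, so its support $A''$ contains $A$. Since $(h',v')$ is taut and $\Gamma\subset\Gamma'$, we have $z'\in P(\Gamma,A'')$ and $\Gamma'\subset E(z')$. By Lemma \ref{finite}(1) there is $\delta>0$ such that $z(m)\geq1+\delta$ and $u(m)\geq1+\delta$ for all meridians $m\notin E$ in $S_\Gamma$. Taking $z'$ close enough to $z$, we may therefore assume $E(z')\subset E$.

Extend $z$ and $u$ by zero to $A''$, and put $u_\varepsilon=u+\varepsilon(z'-z)$. For small $\varepsilon>0$ this vector is positive on $A''$, and $u_\varepsilon\geq(1-C\varepsilon)u$ for a constant $C$. Hence $u_\varepsilon(m)>1$ for the meridians $m\notin E$ in $S_\Gamma$. For $m\in E$ we have
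$$u_\varepsilon(m)=1+\varepsilon(z'(m)-1).$$
Thus $u_\varepsilon\in P(\Gamma,A'')$ and $E(u_\varepsilon)=E(z')$.

By (b) there are foliations $w_\varepsilon\to w$ with $\cut_\Gamma(w_\varepsilon)=u_\varepsilon$. Lemma \ref{wave}, applied to $(k,w_\varepsilon)$, shows that $i(w_\varepsilon,m)\geq1$ for all meridians. Equality holds for $m\in\Gamma'$. So the pair
$$\Big(k+\varepsilon\sum_{\gamma\in\Gamma'\setminus\Gamma}\gamma,\ w_\varepsilon\Big)$$
is taut with set of cores $\Gamma'$. By (d), its arc system is the same as that of $(h',v')$, namely $A'$. The third entry of its label consists of the members of $E(z')$ disjoint from $\Gamma'$, which is $E'$. So the pair lies in $D'$. It converges to $(k,w)$ as $\varepsilon\to0$.
\end{proof}

\section{Proof of Corollary \ref{schottky}}

\begin{lemma}\label{onto}
If $V$ is a handlebody, every weighted disc system equals $h(q_X)$ for some $X$.
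\end{lemma}

\begin{proof}
Extend the given disc system to a pants decomposition $\Pi$ by meridians. In each pair of pants take the three arcs joining distinct boundary circles, with weights $\frac12$. The only curves in $S_\Pi$ are parallel to the boundary. So by Lemma \ref{wave}, any heights and twists give a taut differential.

A vertical saddle connection crosses each cylinder $C_\gamma$ some number $n_\gamma\geq0$ of times, and not all $n_\gamma$ vanish. When the twists change, its horizontal displacement changes by $\sum n_\gamma\Delta t_\gamma$. Hence, for twists outside countably many hyperplanes, the vertical foliation $v$ has no saddle connection. Such a foliation is arational, so it fills together with any multicurve. It satisfies $i(v,m)\geq1$ for all meridians, with equality on $\Pi$. Therefore $(h,v)$ is taut for every weighted multicurve $h$ supported in $\Pi$.
\end{proof}

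\begin{proof}[Proof of Corollary \ref{schottky}]
(1) The map $X\mapsto h(q_X)$ is equivariant and continuous, and locally it meets only finitely many simplices of disc systems. The kernel of $\Mod(V)\to\Out(F_g)$ does not change the dual tree. So we get a continuous equivariant map on $\mathcal S_g$.

Given a free splitting, take a handlebody for each vertex of the quotient graph of groups, and a $1$-handle for each edge. The result is a handlebody with a disc system dual to the splitting. Since $\Mod(V)\to\Out(F_g)$ is onto, it can be identified with $V$ compatibly with the markings. Surjectivity now follows from Lemma \ref{onto}.

(2) Let $w$ have translation length $L>0$ in $\mathcal T_X$. Normalize the Schottky group so that $w(\zeta)=\kappa\zeta$ with $|\kappa|>1$. Each edge on the axis of $w$ corresponds to a lift $C$ of an open cylinder to the domain of discontinuity. The annuli $w^n(C)$ lie on one side of $C$ for $n>0$ and on the other for $n<0$. They tend to $\infty$ and to $0$ respectively, so $C$ separates $0$ from $\infty$.

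The annuli belonging to one period of the axis have total modulus $L$, and they embed disjointly in the torus $\mathbf C^*/\langle w\rangle$. In the metric $|d\zeta|/(2\pi|\zeta|)$ their cores have length at least $1$, and the torus has area $\log|\kappa|/2\pi$. Hence $\log|\kappa|\geq2\pi L$.

(3) The classical parameterization \cite{st,z2} presents each point of $T(F)$ uniquely as a union of flat strips of length $\frac12$ running from boundary to boundary. Their widths are the weights of a filling arc system. Doubling gives a differential $q\in\J$ whose cores are the doubled arcs, with $v(q)=\frac12\partial F$.

Both halves of $S$ are incompressible in $V$, so every meridian crosses $\partial F$. It does so an even number of times, because $\partial F$ separates $S$. Thus $q$ is taut, and $q=q_X$ by uniqueness.
\end{proof}

\section{Proof of Theorem \ref{green}}

\begin{lemma}\label{regular}
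The function $M$ is locally $C^{1,1}$.
\end{lemma}

\begin{proof}
Let $q=q_X$. Let $Y$ be a smooth complex structure on $S$ whose Beltrami coefficient $\mu$ relative to $X$ satisfies $\|\mu\|_\infty\leq\frac12$. In the flat charts $x+iy$ of $q$, the Dirichlet integrals of $dx$ and $dy$ on $Y$ are
$$D_x=\int\frac{|1-\mu|^2}{1-|\mu|^2}\,dx\,dy,\qquad D_y=\int\frac{|1+\mu|^2}{1-|\mu|^2}\,dx\,dy.$$
Since $q$ is taut, the pointwise norm of $dx$ is a conformal metric on $Y$ in which all meridians have length at least $1$. So $M(Y)\leq D_x$.

By the Dirichlet principle, $C_\gamma$ has modulus at least $h_\gamma^2/D_{y,\gamma}$ in $Y$, where $D_{y,\gamma}$ is the part of $D_y$ over $C_\gamma$. Summing over $\gamma$ and using the Cauchy--Schwarz inequality gives $M(Y)\geq M(X)^2/D_y$. The two bounds agree to first order, so
$$M(Y)=M(X)-2\operatorname{Re}\int\mu\,dx\,dy+O\big(\|\mu\|_\infty^2M(X)\big)$$
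with an absolute implied constant.

Represent a chart of $T(S)$ by a smooth family of complex structures. The estimate says that at each point $M$ differs from an affine function by a quadratic error, locally uniformly in the point. Hence $M$ is locally $C^{1,1}$.
\end{proof}

\begin{lemma}\label{generic}
Almost every $X$ lies in a cell of dimension $6g-6$, and on such a cell $q_X$ has simple zeros.
\end{lemma}

\begin{proof}
Consider a cell with label $(\Gamma,A,E)$. Let $Y$ be a component of $S_\Gamma$ with $b$ boundary circles, and let $A_Y$ be the set of arcs in $Y$. The equations of condition 2 on $Y$ are given by the incidence matrix of a connected graph with $b$ vertices and edge set $A_Y$.

If this graph is not bipartite, the matrix has rank $b$. The solution space then has dimension $|A_Y|-b\leq3|\chi(Y)|-b$, with equality only if $A_Y$ is maximal.

If the graph is bipartite, the rank is $b-1$. Each complementary disc has at least four sides on arcs, so $|A_Y|\leq2|\chi(Y)|$. Here $Y$ is not a one-holed torus, since $b\geq2$. It is not a pair of pants either, since condition 2 would force the graph to be a triangle. Thus $|\chi(Y)|\geq2$, and the dimension is less than $3|\chi(Y)|-b$.

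Sum over $Y$ and add $2|\Gamma|$. We find that the cell has dimension at most $6g-6$, with equality only if $A$ is maximal. In that case the critical graph is trivalent, so the zeros are simple. By (c), the cells of smaller dimension are smooth images of polyhedra of smaller dimension. There are countably many of them, so their union has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
For $\tau\in\HH$, replace the flat charts $x+iy$ of $q_X$ by $x+\tau y$. The resulting surfaces $X_\tau$ form the Teichm\"uller disc of $q_X$. The metric critical graph and the circumferences do not change. So by Lemma \ref{wave} the new differential is taut, and it is therefore $q_{X_\tau}$. These affine changes form a group whose orbits in $T(S)$ are the discs, so the discs partition $T(S)$. Moreover
\begin{equation}\label{disc}
M(X_\tau)=M(X)\operatorname{Im}\tau,
\end{equation}
which is harmonic in $\tau$.

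We next show that $-M$ is plurisubharmonic. By Lemmas \ref{regular} and \ref{generic}, it is enough to check this on a cell of dimension $6g-6$. Let $\Sigma\to X$ be the double cover on which $q_X=\omega^2$, and let $H$ be the anti-invariant part of $H^1(\Sigma;\R)$. On $H$ we have the symplectic form $\langle\alpha,\beta\rangle=\frac12\int_\Sigma\alpha\wedge\beta$ and the Hodge star, with $\langle\alpha,*\alpha\rangle>0$ for $\alpha\neq0$.

The class $[\omega]=\xi+i\eta\in H\otimes\mathbf C$ is a holomorphic local coordinate on the space of differentials with simple zeros \cite{hm,ve}. The derivative of the projection to $T(S)$ is complex linear, with kernel
$$H^{1,0}=\{\alpha+i*\alpha\mid\alpha\in H\}.$$
Also $M=\langle\xi,\eta\rangle$.

For a core $\gamma$, let $\widehat\gamma$ be the sum of its two lifts, oriented so that $\omega$ is positive on them. The Poincar\'e duals of the $\widehat\gamma$ span an isotropic subspace $I\subset H$. Let $W\supset I$ be its symplectic orthogonal. There are decompositions
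$$H=W\oplus*I,\qquad W=W_0\oplus I,\qquad *W_0=W_0.$$
On the cell we have $\eta\in I$ and $\xi(\widehat\gamma)=2$. So the cell lies locally in an affine space with direction $W+iI$. This space has real dimension $6g-6$, so the cell is open in it.

Let $\delta=a+ib$ be a tangent vector, with $a\in W$ and $b\in I$. Modulo $H^{1,0}$ it equals $a+*b$. Hence the cell projects to $T(S)$ by a local diffeomorphism. Write $a=a_0+a_1$ with $a_0\in W_0$ and $a_1\in I$. Since $i\delta$ equals $-b+*a$ modulo $H^{1,0}$, the complex structure of $T(S)$ is given by
$$J\delta=(*a_0-b)+ia_1.$$

The functional $\Theta(\delta)=\langle\xi+i\eta,\delta\rangle$ is complex linear on $H\otimes\mathbf C$ and vanishes on $H^{1,0}$. So it defines a $(1,0)$-form on the cell in $T(S)$. As $\langle\eta,a\rangle=\langle\eta,b\rangle=0$, we have
$$\Theta=\langle\xi,d\xi\rangle+i\,dM.$$
Therefore $\Theta=2i\,\partial M$ and $d\Theta=-2i\,\partial\bar\partial M$. It follows that
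$$-i\,\partial\bar\partial M(\delta,J\delta)=\tfrac12\,d\Theta(\delta,J\delta)=\langle a,*a_0-b\rangle=\langle a_0,*a_0\rangle\geq0.$$
This proves that $-M$ is plurisubharmonic.

Finally we compare $M$ with $\sigma$. An annulus with core $\gamma$ has modulus at most $\pi/\ell_X(\gamma)$, which is the modulus of the annular cover. Applied to the cylinders of $q_X$, this gives $M\leq\sigma+(3g-3)\pi$. On the other hand, the geodesics of length $\ell<1$ have disjoint collars of modulus
$$\frac2\ell\arccos\tanh\frac\ell2\geq\frac\pi\ell-1.$$
So $M\geq\sigma-(3g-3)$. In particular $-M+\sigma$ is bounded.

Let $u\leq0$ be plurisubharmonic with $u+\sigma$ bounded above. By \eqref{disc}, the function $u(X_\tau)+M(X_\tau)$ is subharmonic on $\HH$, and its upper limit at each real point is at most $0$. It is also bounded above. By the Phragm\'en--Lindel\"of principle it is at most $0$ everywhere. Taking $\tau=i$ gives $u(X)\leq-M(X)$.
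\end{proof}

\section{Proof of Theorem \ref{nogo}}

We use $L^2$-Betti numbers as in \cite{lu}. Compare the vanishing argument for handlebody groups in \cite{ahhw}.

\begin{proof}[Proof of Theorem \ref{nogo}]
We may assume that $G$ is torsion free. Then $T(S)$ is a model for $EG$. Let $\mathcal C$ be the barycentrically subdivided curve complex.

A point of $\mathcal C$ is a projectively weighted multicurve. Its stabilizer in $G$ has an infinite abelian normal subgroup, consisting of the multitwists about that multicurve which lie in $G$. By a theorem of Cheeger and Gromov \cite[Theorem 7.2]{lu}, all $L^2$-Betti numbers of such a group vanish. If every stabilizer of a $G$-CW complex $\mathcal C$ is infinite and has vanishing $L^2$-Betti numbers, then the $L^2$-Betti numbers of the $G$-space $EG\times\mathcal C$ vanish \cite[Theorem 6.54]{lu}.

Suppose $f:T(S)\to\mathcal C$ is continuous and equivariant. Then $X\mapsto(X,f(X))$ is an equivariant section of the projection $EG\times\mathcal C\to EG$. So the $L^2$-homology of $EG$ is a direct summand of that of $EG\times\mathcal C$, and all $L^2$-Betti numbers of $G$ vanish. Since $G$ has a finite classifying space, this implies $\chi(G)=0$.

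However, by Harer and Zagier \cite{hza}, $\chi(G)$ is the index of $G$ times $\zeta(1-2g)/(2-2g)$, which is not zero. This is a contradiction.
\end{proof}

\end{document}
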